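\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{dfn}{\begin{trivlist}\item[]{\bf Definition}\em }{\end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remarks} }{\end{trivlist}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ob}{\bar{\omega}}

\begin{document}

\title{\bf Bounds on the Rozansky-Witten invariants of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hitchin and Sawon expressed the norm of the curvature of a compact irreducible hyperk\"ahler manifold of real-dimension $4k$ through the characteristic number $\Td^{1/2}[X]$, which is therefore positive. We bound this number from below by an exponential in $k$, and from above by a function of $k$ and $b_2$ which tends to zero with growing $k$ and is attained by both of O'Grady's examples. We show that it controls every Rozansky-Witten invariant, so that all Chern numbers are explicitly bounded in each dimension.

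We also prove, in every dimension, Sawon's conjecture that $b_{\Theta^{k-2}\Theta_2}$ is negative. Our estimate is sharp for $k=2$ and has the correct order as $k$ grows. It gives an unconditional linear bound on $b_2$. The main tool is a Hodge index theorem on the frame bundle.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper concerns the size of the Rozansky-Witten invariants $b_{\Gamma}(X)$. Here $X$ is a compact irreducible hyperk\"ahler manifold of real-dimension $4k$, $\Gamma$ is an oriented trivalent graph with $2k$ vertices, and $b_{\Gamma}(X)$ is an integral of $2k$ copies of the curvature $K$, contracted as $\Gamma$ prescribes. Let $\Theta$ be the graph with two vertices joined by three edges. The main theorem of Sawon's thesis \cite[Theorem 15]{sawon99}, obtained with Hitchin \cite{hs01}, says that
\begin{equation}\label{HS}
\frac{1}{(192\pi^2k)^k}\frac{\|K\|^{2k}}{\vol(X)^{k-1}}=\frac{b_{\Theta^k}(X)}{48^kk!}=\Td^{1/2}[X].
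\end{equation}
Hence $\Td^{1/2}[X]>0$. Jiang \cite{jiang} later proved that $\Td^{1/2}[X]<1$ for $k\geq 2$.

Write $(a)_k=a(a+1)\cdots(a+k-1)$, and let $\Theta_m$ be the necklace graph with $m$ beads. We prove the following.
\begin{itemize}
\item The number (\ref{HS}) satisfies (Theorems \ref{lower} and \ref{upper})
$$\frac{1}{12}\Big(\frac{2e}{9}\Big)^{2k}<\Td^{1/2}[X]\leq(k+1)\frac{(b_2/2)_k}{(b_2)_k}<\frac{4}{\sqrt{\pi k}}.$$
\item For every graph $\Gamma$ we have (Theorem \ref{all})
$$|b_{\Gamma}(X)|\leq(48k)^k\,\Td^{1/2}[X]=\frac{\|K\|^{2k}}{(4\pi^2)^k\vol(X)^{k-1}}.$$
\item For $k\geq 2$ we have (Theorem \ref{sign})
$$-b_{\Theta^{k-2}\Theta_2}(X)\geq\frac{k+6}{(k+3)(13k+14)}\,b_{\Theta^k}(X)>0.$$
\end{itemize}

The first of these determines the scale-invariant norm of the curvature up to a constant independent of the dimension:
$$70\pi^2\cdot 12^{-1/k}<\frac{\|K\|^2}{k\,\vol(X)^{1-1/k}}\leq 192\pi^2.$$
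As far as we know, the only earlier lower bound for $\Td^{1/2}[X]$ in general dimension is the one given by positivity and the integrality of Chern numbers. For $k=2$ the sharp bound $25/32$ follows from Guan's work \cite{guan01,sawon21}. For $k=3$, Fu, Wang, Wang, and Zheng \cite{fwwz} obtained $1/4$, which we raise to $53/97$; the Hilbert scheme has $9/16$. Our upper bound was known for $k=2$ and $3$ \cite{guan01,bs,fwwz}. It is an equality precisely when the Chern classes are polynomials in classes of degree two.

The second result extends (\ref{HS}), as an inequality, to all graphs. It bounds every Chern number explicitly, so each dimension contains finitely many cobordism classes (Corollary \ref{chern}). When $b_2\geq 5$, finiteness also follows from the boundedness theorem of \cite{efgms} and the recent proofs of the SYZ conjecture \cite{em,openai}. Our argument needs no assumption on $b_2$.

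The third result settles the case $m=2$ of Sawon's conjecture \cite{sawon21} that $b_{\Theta^{k-m}\Theta_m}$ has sign $(-1)^{m-1}$. Sawon proved this case for $k=2$. It is equivalent to the positivity of the generalized Fujiki constant of $ch_4$, which Beckmann and Song \cite{bs} expected and took as the hypothesis of their main inequality. Our estimate is an equality for the Hilbert scheme of two points on a K$3$ surface, and is within a factor $13/3$ of the value for the Hilbert scheme in every dimension. It gives (Corollary \ref{betti})
$$b_2(X)\leq 11k-23+\frac{192}{k+6}.$$
The bound $b_2\leq 23$ is known for $k=2$ and $3$ \cite{guan01,fwwz}. Fu, Wang, and Zheng \cite{fwz} have obtained $b_2\leq 8k+13$ for $k\geq 5$, and announced $b_2\leq 24$ for $k=4$. Their proof uses the SYZ theorem and assumes a proposition from a preprint on the bases of Lagrangian fibrations. Our bound uses no fibrations. It is smaller than $8k+13$ for $k=5,6,7$ and larger for $k\geq 8$.

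We do not reach the optimal statement which the examples suggest, namely that Beauville's two families are extremal:
$$\frac{(k+3)^k}{4^kk!}\leq\Td^{1/2}[X]\leq\frac{(k+1)^{k+1}}{4^kk!}.$$
Both sides have exponential rate $e/4\approx 0.68$. Our lower bound has rate about $0.36$, and for fixed $b_2$ our upper bound decays only like a power of $k$. We also prove nothing about the signs for $\Theta_m$ with $m\geq 3$.

In Section 1 we pass to the frame bundle, where each component of the curvature is a closed form, and prove a Hodge index theorem there. Section 2 compares an arbitrary graph with $\Theta^k$. Section 3 contains the two bounds on $\Td^{1/2}[X]$, and Section 4 treats $\Theta_2$. Appendix A compares the bounds with known examples.

\begin{rmk}
We follow the notation of \cite{sawon99}. Irreducible means that the holonomy is $\Sp(k)$. Changing the normalization of the contractions multiplies all $b_{\Gamma}$ by the same constant, so we use (\ref{HS}) to fix it and otherwise work with ratios. We often omit the wedge sign.
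\end{rmk}

\section{Definitions and basic properties}

\subsection{Positive forms}

Regard $X$ as a complex manifold using $I$. Let $T$ be its holomorphic tangent bundle and $\omega=\omega_2+i\omega_3$ its holomorphic symplectic form. Lowering an index of $K$ with $\omega$ gives the $\db$-closed form
$$\Phi\in\Omega^{0,1}(X,\Sym^3T^*).$$
Placing $\Phi$ at the vertices of $\Gamma$ and contracting along the edges with the dual $\tilde{\omega}$ of $\omega$ gives a form $\Gamma(\Phi)\in\Omega^{0,2k}(X)$. The invariant $b_{\Gamma}(X)$ is a fixed multiple of $\int_X\Gamma(\Phi)\omega^k$.

Let $j$ be complex conjugation followed by $J$. It acts antilinearly on all complex tensors, respects products and contractions, and preserves types. Its square is $(-1)^r$ on tensors of rank $r$. Since $J$ preserves the curvature and carries $\omega$ to $\ob$, the tensors $\omega$, $\ob$, and $\Phi$ are fixed by $j$.

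\begin{dfn}
A $(0,2)$-form $\eta$ is real if $j\eta=\eta$. It is semipositive if at each point it is a sum of terms $\xi\wedge j\xi$, with $\xi$ of type $(0,1)$. It is positive if it is also non-degenerate.
\end{dfn}
These are the $q$-real and $q$-positive forms of Verbitsky; see \cite{av06}. Real forms correspond to quaternionic Hermitian matrices, and $\eta^k/\ob^k$ is the Moore determinant. The form $\ob$ is positive, and a product of $k$ semipositive forms is a non-negative multiple of $\ob^k$. We need the quaternionic Aleksandrov inequality \cite{alesker}, a case of G{\aa}rding's inequality for hyperbolic polynomials. It says that if $\mu$ is positive, $\nu$ is a product of $k-2$ positive forms, and $\eta$ is real, then at each point
\begin{equation}\label{alex}
\eta\mu\nu=0\quad\Longrightarrow\quad\eta^2\nu/\ob^k\leq 0.
\end{equation}

\subsection{The frame bundle}

Let $E=\mathbb{C}^{2k}$, with its symplectic form $\epsilon$, quaternionic structure $j$, and Hermitian product $h(u,v)=\epsilon(u,jv)$. A {\em standard basis\/} is a unitary basis $e_1,\ldots,e_{2k}$ with $e_{2i}=je_{2i-1}$; we fix one. Let $P\rightarrow X$ be the principal $\Sp(k)$-bundle of isomorphisms $E\rightarrow T_x$ which respect the symplectic forms and $j$. A point of $P$ determines a coframe $\phi^a$ of type $(1,0)$. Put $\psi^a=\overline{\phi^a}$. Then $\psi^{2i}=j\psi^{2i-1}$ and
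$$\omega=\sum_i\phi^{2i-1}\phi^{2i},\qquad\ob=\sum_i\psi^{2i-1}\psi^{2i}.$$

By a $(0,q)$-form on $P$ we mean a polynomial of degree $q$ in the $\psi^a$ with coefficients in $C^{\infty}(P)$. Let $Z_a$ and $Z_a'$ be the horizontal lifts, for the Levi-Civita connection, of the vectors $\bar{e}_a$ and $-J\bar{e}_a$ of the frame. Define $\db=\sum\psi^aZ_a$, where $Z_a$ acts on the coefficients. Then $j\db j^{-1}=\sum\psi^aZ_a'$.

The connection has no torsion, so the bracket of two of these vector fields is vertical and is given by the curvature. The curvature has type $(1,1)$ for both $I$ and $J$. Therefore $[Z_a,Z_b]=0$, and $[Z_a,Z_b']$ is symmetric in $a$ and $b$. The first fact gives $\db^2=0$. The second shows that, for a real function $f$, the exact form
$$Df=\db(j\db f)=\sum\psi^a\psi^bZ_aZ_b'f$$
is real, because $jDf=\sum\psi^a\psi^bZ_b'Z_af$.

On the components of a tensor-valued form on $X$, this operator is the usual Dolbeault operator. So each $f\in E^{\otimes 3}$ gives a {\em closed\/} $(0,1)$-form $\Phi(f)$ on $P$, and $j\Phi(f)=\Phi(jf)$. The forms $\psi^a$ are closed as well.

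For a $(0,2k)$-form $\beta$ on $P$, let $\av(\beta)$ be the mean value of $\beta/\ob^k$ for the natural measure on $P$. It is invariant under $\Sp(k)$. The fields $Z_a$ are divergence-free, so $\av$ vanishes on exact forms.

\subsection{A Hodge index theorem}

We now make (\ref{alex}) global by solving a linear equation. The method is classical in convex and K\"ahler geometry; see Xiao \cite{xiao} for a close analogue. On $P$ the equation is only subelliptic, and irreducibility is what makes it solvable.

\begin{prp}\label{index}
Let $k\geq 2$. Let $\mu,\mu_1,\ldots,\mu_{k-2}$ be closed semipositive forms on $P$, and put $\nu=\mu_1\cdots\mu_{k-2}$. Then every closed real $(0,2)$-form $\eta$ on $P$ satisfies
$$\av(\eta\mu\nu)^2\geq\av(\eta^2\nu)\,\av(\mu^2\nu).$$
\end{prp}
\begin{prf}
By adding small multiples of $\ob$ and taking a limit, we may assume that $\mu$ and the $\mu_i$ are positive. After subtracting a multiple of $\mu$ from $\eta$, it is enough to show that $\av(\eta\mu\nu)=0$ implies $\av(\eta^2\nu)\leq 0$.

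Consider the operator $Lf=(Df)\mu\nu/\ob^k$ on real functions. Since $\mu\nu$ is closed, the mean value of $gLf$ is
$$-\av(\db g\wedge j\db f\wedge\mu\nu).$$
The expression $\xi\wedge j\xi'\wedge\mu\nu/\ob^k$ is a positive definite Hermitian form in $\xi$ and $\xi'$. Since $gLf$ is real, we may replace this form by its real part. Hence $L=-\sum Y_r^*Y_r$ for some real vector fields $Y_r$ which frame the horizontal distribution.

The metric is Einstein, hence real-analytic \cite{dk81}. So at every point the curvature and its covariant derivatives span the holonomy algebra $\mathfrak{sp}(k)$ \cite[II.10 and III.9]{kn63}. These are the vertical parts of iterated brackets of horizontal fields, so the $Y_r$ and their brackets span the tangent bundle of $P$. By H\"ormander's theorem \cite{hormander}, $L$ is hypoelliptic and satisfies a subelliptic estimate. As $P$ is compact and connected, $L$ has compact resolvent and its kernel consists of the constants. Every smooth function of mean zero is therefore of the form $Lf$ with $f$ smooth.

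Choose $f$ so that $(\eta+Df)\mu\nu=0$ everywhere. The form $\eta+Df$ is real and $Df$ is exact, so (\ref{alex}) gives
$$\av(\eta^2\nu)=\av((\eta+Df)^2\nu)\leq 0.$$
\end{prf}

\begin{cor}\label{iso}
A closed semipositive form $\eta$ on $P$ satisfies
$$\av(\eta^k)\leq\av(\eta\,\ob^{k-1})^k.$$
\end{cor}
\begin{prf}
We may assume that $\eta$ is positive. The numbers $m_r=\av(\eta^r\ob^{k-r})$ are then positive, and $m_0=1$. Proposition \ref{index} gives $m_r^2\geq m_{r-1}m_{r+1}$, so $m_k\leq m_1^k$.
\end{prf}

\section{Arbitrary graphs}

The comparison of a graph with $\Theta^k$ holds pointwise. Write $\Phi_{abc}=\Phi(e_a\otimes e_b\otimes e_c)$. Since $\tilde{\omega}=\sum e_a\otimes je_a$, the form $\Theta(\Phi)$ equals, up to sign, the semipositive form
$$\vartheta=\sum_{a,b,c}\Phi_{abc}\wedge j\Phi_{abc}.$$

\begin{thm}\label{all}
For every oriented trivalent graph $\Gamma$ with $2k$ vertices
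$$|b_{\Gamma}(X)|\leq\frac{k^k}{k!}\,b_{\Theta^k}(X)=(48k)^k\,\Td^{1/2}[X]=\frac{\|K\|^{2k}}{(4\pi^2)^k\vol(X)^{k-1}}.$$
\end{thm}
\begin{prf}
The equalities follow from (\ref{HS}). As $\vartheta^k/\ob^k\geq 0$, it suffices to prove at each point that
$$|\Gamma(\Phi)|\leq\frac{k^k}{k!}|\vartheta^k|.$$
Both forms lie in the same line, so we may use any norm. If $\Gamma$ has a loop then $\Gamma(\Phi)=0$, because $\Phi$ is symmetric and $\tilde{\omega}$ is skew. If the $\Phi_{abc}$ do not span the $(0,1)$-forms, both sides vanish.

In the remaining case give the $(0,1)$-forms the quotient norm induced by the surjection $\Phi$ from $E^{\otimes 3}$. The orthogonal complement of $\ker\Phi$ is preserved by $j$, so it has a unitary basis $f_1,jf_1,\ldots,f_k,jf_k$. Its image $\xi_1,j\xi_1,\ldots,\xi_k,j\xi_k$ is a unitary basis of the $(0,1)$-forms. Neither $\vartheta$ nor $\sum|\Phi_{abc}|^2$ depends on the unitary basis of $E^{\otimes 3}$ used to compute it. Hence
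$$\vartheta=2\sum_i\xi_i\wedge j\xi_i,\qquad|\vartheta^k|=2^kk!,\qquad\sum_{a,b,c}|\Phi_{abc}|^2=2k.$$

Now $\Gamma(\Phi)$ is a signed sum, over all ways of putting an index on each edge, of products of $2k$ forms $\Phi_{abc}$. The norm of such a product is at most the product of the norms. Each summation index occurs in exactly two factors. Applying the Cauchy-Schwarz inequality to one edge at a time gives
$$|\Gamma(\Phi)|\leq\Big(\sum|\Phi_{abc}|^2\Big)^k=(2k)^k.$$
\end{prf}

\section{Characteristic numbers}

In this section we combine $\Td[X]=k+1$ with Nieper-Wi{\ss}kirchen's extension of (\ref{HS}) \cite{nieper}. The latter says that, for a suitable positive multiple $q$ of the Beauville-Bogomolov form,
\begin{equation}\label{nieper}
\int_X\Td^{1/2}e^{\alpha}=\Td^{1/2}[X]\,\big(1+q(\alpha)/2\big)^k\qquad\mbox{for all }\alpha\in H^2(X,\mathbb{C}).
\end{equation}

\subsection{The Todd class as an average}

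Let $\mathfrak{g}\cong\mathfrak{sp}(k)$ be the space of $j$-invariant elements of $\Sym^2E$, with the norm induced from $E\otimes E$. For $A\in\mathfrak{g}$ put $\xi_a=\Phi(A\otimes e_a)$, and define
$$F_A=\sum_a\phi^a\xi_a,\qquad\eta_A=\sum_i\xi_{2i-1}\xi_{2i}.$$
The form $F_A$ is the component of the curvature along $A$. Since $\xi_{2i}=j\xi_{2i-1}$, the form $\eta_A$ is closed and semipositive. By $\Sp(k)$-invariance there is a constant $\kappa\geq 0$ such that
\begin{equation}\label{degree}
\av(\eta_A\ob^{k-1})=\kappa|A|^2.
\end{equation}

For $u\in E$ let $B(u)=i\,u\cdot ju\in\mathfrak{g}$, where the dot is the symmetrized tensor product. Let $u_m$ and $u_m'$, for $m\geq 1$, be independent standard complex Gaussian vectors in $E$. Define a random element of $\mathfrak{g}$ by
\begin{equation}\label{levy}
A=\frac{1}{4\pi^2}\sum_{m=1}^{\infty}\frac{B(u_m)-B(u_m')}{m}.
\end{equation}
The terms are independent with mean zero, and the series converges in every $L^p$. This is a version of L\'evy's stochastic area, whose relation to the $\hat{A}$-genus is well known \cite{bismut}.

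\begin{prp}\label{average}
Let $c=(k!)^{-2}\int_X\omega^k\ob^k>0$. Then for all $\tau$
$$\int_X\Td\;e^{\omega+\tau\ob}=c\;\Ex\,\av\big((\tau\ob+\eta_A)^k\big).$$
\end{prp}
\begin{prf}
We have $F_{B(u)}=i\,\omega(u,Kju)=-i\,h(Ku,u)$. Let $\pm\gamma_1,\ldots,\pm\gamma_k$ be the formal eigenvalues of $iK/2\pi$. For real $a$, the Gaussian integral gives
$$\Ex\exp(iaF_{B(u)})=\det(1-aK)^{-1}=\prod_l(1+4\pi^2a^2\gamma_l^2)^{-1}.$$
By independence
$$\Ex\exp(iF_A)=\prod_l\prod_m\Big(1+\frac{\gamma_l^2}{4\pi^2m^2}\Big)^{-2}=\prod_l\Big(\frac{\gamma_l/2}{\sinh(\gamma_l/2)}\Big)^2,$$
which is the Chern-Weil form of $\Td$.

In $\exp(\omega+iF_A)$, the terms involving the pair $\phi^1,\phi^2$ contribute $\phi^1\phi^2(1+\xi_1\xi_2)$ to the top holomorphic degree, and similarly for the other pairs. So the part of holomorphic degree $2k$ is $\exp(\eta_A)\,\omega^k/k!$. Now multiply by $e^{\tau\ob}$, take the expectation, and integrate.
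\end{prf}
In particular the Riemann-Roch polynomial has non-negative coefficients, as Jiang \cite{jiang} showed by another method. A similar pointwise positivity for Segre forms is used in \cite{fwwz}.

\subsection{The lower bound}

We need to know that $|A|$ is well concentrated.

\begin{lem}\label{moment}
The random element (\ref{levy}) satisfies
$$M_k:=\frac{\Ex|A|^{2k}}{(\Ex|A|^2)^k}<12k\Big(\frac{81}{8e^2}\Big)^k.$$
\end{lem}
\begin{prf}
We may drop the factor $1/4\pi^2$. Write $u_m=(v_m+w_m)/\sqrt{2}$ and $u_m'=(v_m-w_m)/\sqrt{2}$. The $v_m$ and $w_m$ are again independent standard Gaussians, and
$$A=\sum_m\frac{i}{m}(v_m\cdot jw_m+w_m\cdot jv_m).$$
Given the $v_m$, this is a centred Gaussian vector in $\mathfrak{g}$.

For $C\in\mathfrak{g}$ let $C(v)\in E$ be its contraction with $v$ by $\epsilon$, so that $|C(jv)|=|C(v)|$. The inner product of $C$ with $i(v\cdot jw+w\cdot jv)$ is $\pm 2\,\mathrm{Im}\,h(C(v),w)$, whose variance in $w$ is $2|C(v)|^2$. The Hermitian operator
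$$\sum_mm^{-2}\big(v_mv_m^*+(jv_m)(jv_m)^*\big)$$
commutes with $j$. It is therefore diagonal in some standard basis, with eigenvalue $\lambda_i\geq 0$ on $e_{2i-1}$ and $e_{2i}$. Taking the trace gives
$$\sum_i\lambda_i=\Sigma,\qquad\mbox{where }\Sigma=\sum_mm^{-2}|v_m|^2.$$
The conditional covariance of $A$ is thus the quadratic form $\sum\lambda_iQ_i$, where
$$Q_i(C)=|C(e_{2i-1})|^2+|C(e_{2i})|^2.$$
So, given the $v_m$, the variable $|A|^2$ has the law of $\sum\lambda_iQ_i(G)$, with $G$ a standard Gaussian in $\mathfrak{g}$. All the $Q_i(G)$ have the law of a single variable $\chi$. By convexity $\Ex|A|^{2k}\leq\Ex\Sigma^k\,\Ex\chi^k$, while $\Ex|A|^2=\Ex\Sigma\,\Ex\chi$.

The non-zero eigenvalues of $Q_i$ are $1$ with multiplicity $3$, and $1/2$ with multiplicity $4k-4$. Hence $\Ex\chi=2k+1$ and $\Ex\Sigma=k\pi^2/3$, and
$$\Ex e^{z\chi}=(1-2z)^{-3/2}(1-z)^{2-2k},\qquad\Ex e^{z\Sigma}=\prod_m(1-z/m^2)^{-2k}.$$
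We use $y^k\leq k!\,z^{-k}e^{zy}$, with $z=1/3$ for $\chi$ and $z=1/4$ for $\Sigma$. With Wallis' product this gives
$$\Ex\chi^k\leq\frac{4}{\sqrt{3}}\,k!\Big(\frac{27}{4}\Big)^k,\qquad\Ex\Sigma^k\leq k!\,\pi^{2k}.$$
Finally $k!\leq e\sqrt{k}\,(k/e)^k$ and $(2k+1)^k\geq\frac{3}{2}(2k)^k$, so
$$M_k\leq\frac{4}{\sqrt{3}}\,\frac{(k!)^2}{k^k(2k+1)^k}\Big(\frac{81}{4}\Big)^k\leq\frac{8e^2}{3\sqrt{3}}\,k\Big(\frac{81}{8e^2}\Big)^k.$$
The constant $8e^2/3\sqrt{3}$ is less than $12$.
\end{prf}

\begin{thm}\label{lower}
Every compact irreducible hyperk\"ahler manifold of real-dimension $4k$ satisfies
$$\Td^{1/2}[X]\geq\frac{k+1}{2^kM_k}>\frac{1}{12}\Big(\frac{2e}{9}\Big)^{2k}.$$
\end{thm}
\begin{prf}
The value $q(\omega+\tau\ob)$ is a positive multiple of $\tau$. So (\ref{nieper}) gives, for some $r>0$,
$$\int_X\Td^{1/2}e^{\omega+\tau\ob}=c(\tau+r)^k,\qquad\Td^{1/2}[X]=cr^k.$$
The degree four part of $\Td$ is twice that of $\Td^{1/2}$. Comparing the coefficients of $\tau^{k-1}$ here and in Proposition \ref{average}, and using (\ref{degree}), we find $\kappa\,\Ex|A|^2=2r$. Now put $\tau=0$ in Proposition \ref{average} and apply Corollary \ref{iso} to each $\eta_A$:
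$$k+1=c\,\Ex\,\av(\eta_A^k)\leq c\kappa^k\,\Ex|A|^{2k}=c(2r)^kM_k=2^kM_k\,\Td^{1/2}[X].$$
The second inequality of the theorem follows from Lemma \ref{moment}.
\end{prf}

\subsection{The upper bound}

Let $SH\subset H^*(X,\mathbb{R})$ be the subalgebra generated by $H^2$. Let $L$ and $\Lambda$ be the Lefschetz operators of the K\"ahler class $\omega_2$. The subalgebra $SH$ is preserved by $L$ and $\Lambda$, and the intersection pairing is non-degenerate on it \cite{ll97,verbitsky96}. The real part of Jiang's identity \cite[Corollary 3.19]{jiang} says that
\begin{equation}\label{jiang}
\Lambda\,\Td^{1/2}=\rho\,L\,\Td^{1/2}\qquad\mbox{for some }\rho>0.
\end{equation}
Guan \cite{guan01} and Beckmann and Song \cite{bs} obtained inequalities by projecting $c_2$ to $SH$. We project the whole of $\Td^{1/2}$, and use (\ref{jiang}) to control the remainder. The projection itself was computed by Beckmann \cite{beckmann}.

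\begin{thm}\label{upper}
Every compact irreducible hyperk\"ahler manifold of real-dimension $4k$ satisfies
$$\Td^{1/2}[X]\leq(k+1)\frac{(b_2/2)_k}{(b_2)_k}<\frac{4}{\sqrt{\pi k}}.$$
The first inequality is an equality if and only if all Chern classes of $X$ lie in $SH$.
\end{thm}
\begin{prf}
Put $a=\Td^{1/2}[X]$ and $b=b_2/2$. Let $\mathfrak{q}\in\Sym^2H^2$ be dual to $q$. Inserting $\mathfrak{q}$ into an integral against $e^{\alpha}$ amounts to applying the Laplacian of $q$ in the variable $\alpha$. This Laplacian sends $(q/2)^m$ to $2m(b+m-1)(q/2)^{m-1}$. By (\ref{nieper}) we have $\int_Xe^{\alpha}=a(q/2)^k$, and so
$$\int_X\mathfrak{q}^me^{\alpha}=a\,d_m\frac{k!}{(k-m)!}\Big(\frac{q(\alpha)}{2}\Big)^{k-m},\qquad d_m=2^m\frac{(b)_k}{(b)_{k-m}}.$$
Therefore $v'=\sum_{m=0}^k\mathfrak{q}^m/(m!\,d_m)$ has the same integral against every $e^{\alpha}$ as $\Td^{1/2}$. Powers of classes $\alpha$ span $SH$, so $v''=\Td^{1/2}-v'$ is orthogonal to $SH$. By Vandermonde's identity
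$$\int_X(v')^2=a\sum_m\binom{k}{m}\frac{d_k}{d_md_{k-m}}=a\sum_m\binom{k}{m}\frac{(b)_m(b)_{k-m}}{(b)_k}=a\frac{(2b)_k}{(b)_k}.$$
Since $k+1=\int_X(v')^2+\int_X(v'')^2$, we must show that $\int_X(v'')^2\geq 0$.

The operators $L$ and $\Lambda$ are self-adjoint for the intersection pairing on even cohomology, so they preserve $SH^{\perp}$. Hence $v''$ also satisfies (\ref{jiang}). Its components are real, and of type $(p,p)$ with $p$ even for the complex structure $J$. Write its Lefschetz decomposition as
$$v''=\sum L^l\gamma_{p,l},\qquad 0\leq l\leq 2k-2p,\quad p+l\mbox{ even},$$
with $\gamma_{p,l}$ real, primitive, and of type $(p,p)$. Equation (\ref{jiang}) becomes
$$(l+1)(2k-2p-l)\,\gamma_{p,l+1}=\rho\,\gamma_{p,l-1},\qquad\gamma_{p,-1}=0.$$
So $\gamma_{p,l}$ vanishes for odd $l$, and hence for odd $p$. When $p$ and $l$ are even it is a positive multiple of $\gamma_{p,0}$. It follows that
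$$\int_X(v'')^2=\sum_{p\ \mathrm{even}}C_p\int_X\gamma_{p,0}^2\,\omega_2^{2k-2p},\qquad C_p>0.$$
By the Hodge-Riemann relations this is non-negative, and it is zero only if $v''=0$. That happens exactly when $\log\Td^{1/2}$ lies in $SH$. Each even component of the Chern character of positive degree occurs in this logarithm with non-zero coefficient, which gives the case of equality.

The bound does not increase with $b_2$, and $b_2\geq 3$. For $b_2=3$ it equals
$$\frac{2(2k+1)}{k+2}\binom{2k}{k}4^{-k}<\frac{4}{\sqrt{\pi k}}.$$
\end{prf}
Setting $b_2=2$ in the bound gives $1$, so Theorem \ref{upper} contains Jiang's inequality.

\begin{cor}\label{chern}
Let $s_{\lambda}=\lambda!\,ch_{\lambda}(T)$. For every even partition $(\lambda_1,\ldots,\lambda_r)$ of $2k$
$$|s_{\lambda_1}\cdots s_{\lambda_r}(X)|\leq(2k-1)!!\,(48k)^k\,\Td^{1/2}[X]\leq(2k-1)!!\,(48k)^k.$$
In particular, the compact irreducible hyperk\"ahler manifolds of a given dimension lie in finitely many complex cobordism classes.
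\end{cor}
\begin{prf}
By \cite[Proposition 5]{sawon99} this Chern number is, up to sign, the invariant of a polywheel, which is a sum of $(2k-1)!!$ graphs. Apply Theorems \ref{all} and \ref{upper}. These numbers are integers, and they determine the cobordism class.
\end{prf}

\section{The necklace graph $\Theta_2$}

Assume now that $k\geq 2$, and put
$$\delta=-\frac{b_{\Theta^{k-2}\Theta_2}(X)}{b_{\Theta^k}(X)}.$$
We will apply Proposition \ref{index} to forms quadratic in the curvature, taking for $\nu$ a product of the $\psi^a$. This restricts the Hodge index theorem to a quaternionic plane in the tangent space. Deducing geometric inequalities from positivity in a four-fold integral is in the spirit of the bootstrap method of \cite{bh20}.

\subsection{Symbolic notation}

Identify $E^*$ with $E$ using $\epsilon$, and identify $\psi^a$ with $e_a$. At a point of $P$ the curvature $\Phi$ then becomes a $j$-invariant element of $\Sym^4E$ \cite[Subsection 1.4]{sawon99}. Write it as a finite sum $\sum v^4$ of fourth powers. In what follows $v_1,\ldots,v_4$ run independently over the vectors of this sum. An expression of degree four in each of them gives, after summation, a polynomial in $\Phi$ which does not depend on the decomposition. Put
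$$[ab]=\epsilon(v_a,v_b),\qquad x=[12][34],\quad y=[13][42],\quad z=[14][23],$$
and let $s=y+z$. The Pfaffian of the matrix $([ab])$ is $t=x+s$, and $v_1v_2v_3v_4\,\ob^{k-2}$ is a fixed positive multiple of $t\,\ob^k$.

For a cubic form $p(x,y,z)$, let $\{p\}$ be the mean value over $X$ of $\sum t\,p$. The real form $\sum[12]^3v_1v_2$ is $\pm\Theta(\Phi)$, and is cohomologous to a non-zero real multiple of $\ob$. Hence $\{x^3\}>0$, and we rescale $\{\ \}$ so that $\{x^3\}=1$.

\begin{lem}\label{brackets}
We have $\{x^2s\}=-2\delta$ and $\{xs^2\}=-3\delta$.
\end{lem}
\begin{prf}
Relabelling $v_1,\ldots,v_4$ permutes $x,y,z$ and multiplies all three by a common sign. All six permutations occur. As $tp$ has even degree, $\{p\}$ is unchanged when the variables of $p$ are permuted.

A two-wheel $w_2$ has symbol $\pm[12]^2$, with $v_1$ and $v_2$ on its spokes. Closing a union of wheels is the skew-symmetric contraction of the spokes \cite[Subsection 2.2]{sawon99}. So in the relation $\langle w_2^2\rangle=\Theta^2+2\Theta_2$ the left side has symbol $x^2(x+y+z)$, and the term $x^3$ is $\Theta^2$. Both $\Theta^2(\Phi)$ and $\Theta_2(\Phi)$ are cohomologous to multiples of $\ob^2$, and the ratio of these multiples is $-\delta$. Thus $\{x^2y\}=-\delta$.

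The analytic form of the IHX relation \cite[Subsection 1.6]{sawon99} says that
$$\sum[12]\,(v_1^2\cdot v_2^2)\otimes(v_1\wedge v_2)\in\Omega^{0,2}(X,\Sym^4T)$$
is $\db$-exact. Its contraction with itself is then exact too. The pairing of $v_1^2\cdot v_2^2$ with $v_3^2\cdot v_4^2$ is $(y^2+z^2-4yz)/6$. Hence $\{x(y^2+z^2-4yz)\}=0$, which gives $\{xyz\}=-\delta/2$. The lemma follows on expanding $s=y+z$.
\end{prf}

\subsection{Averaging over quaternionic planes}

Put $N=2k$. Let $U\subset E$ be the span of $e_1,\ldots,e_4$, and let $\pi$ be the orthogonal projection to $U$. For a polynomial $p$ in the six brackets $[ab]$, write $p_U$ for its value on $\pi v_1,\ldots,\pi v_4$. The average of $p_U(gv_1,\ldots,gv_4)$ over $g\in\Sp(k)$ is an invariant polynomial. It is therefore a polynomial $\mathcal{M}p$ in the brackets, which is unique because $N\geq 4$.

Let $\mathcal{H}_l$ be the space of homogeneous polynomials of degree $l$ in the brackets which are killed by
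$$\Delta=\partial_{12}\partial_{34}+\partial_{13}\partial_{42}+\partial_{14}\partial_{23}.$$
The next lemma is a form of the classical moment formula for quaternionic Wishart matrices.

\begin{lem}\label{wishart}
The operator $\mathcal{M}$ acts on $t^n\mathcal{H}_l$ as the scalar
$$\frac{(4)_{l+n}\,(2)_n}{(N)_{l+n}\,(N-2)_n}.$$
\end{lem}
\begin{prf}
The group $\mathrm{GL}(4)$ acts by linear substitutions of $v_1,\ldots,v_4$, and commutes with $\mathcal{M}$. The polynomial ring is the direct sum of the spaces $t^n\mathcal{H}_l$, which are irreducible and pairwise non-isomorphic. So $\mathcal{M}$ is a scalar on each.

To find it, take $p=[12]^lt^n$ and $(v_1,v_2,v_3,v_4)=(u,ju,u',ju')$, where $u$ and $u'$ are independent standard Gaussians in $E$. Then $[12]=|u|^2$ and $t=|u|^2|u''|^2$, where $u''$ is the component of $u'$ orthogonal to $u$ and $ju$. The variables $|u|^2$ and $|u''|^2$ are independent Gamma variables with parameters $N$ and $N-2$. Hence $\Ex p=(N)_{l+n}(N-2)_n$. The same calculation in $U$ gives $\Ex p_U=(4)_{l+n}(2)_n$. The Gaussian law is $\Sp(k)$-invariant, so $\Ex p_U=\Ex\mathcal{M}p$.
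\end{prf}

\subsection{The sign of the invariant}

\begin{thm}\label{sign}
Every compact irreducible hyperk\"ahler manifold of real-dimension $4k\geq 8$ satisfies
$$-b_{\Theta^{k-2}\Theta_2}(X)\geq\frac{k+6}{(k+3)(13k+14)}\,b_{\Theta^k}(X)>0.$$
\end{thm}
\begin{prf}
Give $\Lambda^2U$ the bilinear form
$$(v_1\wedge v_2,v_3\wedge v_4)=[13][24]-[14][23],$$
which is positive definite on the $j$-invariant elements. The vector $e_1\wedge e_2+e_3\wedge e_4$ has square $2$, and its pairing with $v_1\wedge v_2$ is $[12]$. Its orthogonal complement is the complexification of $\mathbb{R}^5$, on which $\Sp(2)$ acts through $\mathrm{SO}(5)$. Let $p_{ab}$ be the projection of $\pi v_a\wedge\pi v_b$ to this complement. Then
$$(p_{12},p_{34})=-s_U-\tfrac{1}{2}x_U,\qquad(p_{ab},p_{ab})=\tfrac{1}{2}[ab]_U^2.$$

For a real traceless symmetric bilinear form $f$ on $\mathbb{R}^5$, define a $(0,2)$-form on $P$ by
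$$\eta_f=\sum[12]\,f(p_{12},p_{12})\;v_1\wedge v_2.$$
The coefficient is cubic in each of $v_1$ and $v_2$. So $\eta_f$ is a constant linear combination of products of two components of $\Phi$, and is closed. It is real, because the vectors $jv$ also decompose $\Phi$, and replacing $v_1,v_2$ by $jv_1,jv_2$ conjugates the coefficient.

Let $\nu=\prod_{i=3}^k\psi^{2i-1}\psi^{2i}$. This is a product of $k-2$ closed semipositive forms, and $\av(\ob^2\nu)>0$. The linear function $f\mapsto\av(\eta_f\ob\nu)$ is $\Sp(2)$-invariant. It vanishes, because the forms $f$ make up a non-trivial irreducible representation. Proposition \ref{index}, with $\mu=\ob$, now gives
\begin{equation}\label{negative}
\av(\eta_f^2\nu)\leq 0.
\end{equation}

We sum (\ref{negative}) over an orthonormal basis of forms $f$. We have
$$\sum_ff(p_{12},p_{12})f(p_{34},p_{34})=(p_{12},p_{34})^2-\tfrac{1}{5}(p_{12},p_{12})(p_{34},p_{34})=R_U,$$
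where $R=s^2+sx+x^2/5$. Also $v_1v_2v_3v_4\,\nu=t_U\,\ob^k/k!$. So the mean value of $\sum x\,(tR)_U$ over $P$ is non-positive. Averaging first over the fibres of $P$, we obtain
\begin{equation}\label{key}
\big\{x\,\mathcal{M}(tR)/t\big\}\leq 0.
\end{equation}

It remains to evaluate the left side. We have $\Delta x=1$, $\Delta s=2$, $\Delta x^2=4x$, $\Delta(xs)=s+2x$, and $\Delta s^2=6s$. Hence
$$H_2=2x-s\in\mathcal{H}_2,\qquad H_4=3x^2-6xs+s^2\in\mathcal{H}_4.$$
Expanding shows that $50R=H_4-14tH_2+35t^2$. By Lemma \ref{wishart},
$$\frac{50\,\mathcal{M}(tR)}{t}=\frac{3360}{(N)_3(N-2)}\left(\frac{4H_4}{(N+3)(N+4)}-\frac{21\,tH_2}{(N+3)(N-1)}+\frac{30\,t^2}{N(N-1)}\right).$$
By Lemma \ref{brackets},
$$\{xH_4\}=3+9\delta,\qquad\{xtH_2\}=2+\delta,\qquad\{xt^2\}=1-7\delta.$$
After clearing denominators, (\ref{key}) becomes
$$4N(N-1)(1+3\delta)-7N(N+4)(2+\delta)+10(N+3)(N+4)(1-7\delta)\leq 0,$$
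that is,
$$10(N+12)\leq 5(N+6)(13N+28)\,\delta.$$
Setting $N=2k$ gives the theorem.
\end{prf}

For the Hilbert scheme $S^{[k]}$ of a K$3$ surface, $\delta=(k+1)/(3(k+3)^2)$; this can be read off from its Riemann-Roch polynomial \cite{bs}. So Theorem \ref{sign} is an equality for $S^{[2]}$, and the order $1/k$ of the bound cannot be improved.

\subsection{Consequences}

\begin{cor}\label{betti}
Let $X$ be a compact irreducible hyperk\"ahler manifold of real-dimension $4k\geq 8$. Then
$$\int_Xch_4(T)\,\omega_1^{2k-4}>0\qquad\mbox{and}\qquad b_2(X)\leq 11k-23+\frac{192}{k+6}.$$
If $k=3$ then $\Td^{1/2}[X]\geq 53/97$.
\end{cor}
\begin{prf}
The class $s_4$ corresponds to $-\langle w_4\rangle=-\frac{5}{2}\Theta_2$ \cite[Subsection 2.2 and Appendix A]{sawon99}. So its generalized Fujiki constant has the sign of $\delta$, which gives the first claim.

Guan's inequality, proved in all dimensions by Sawon \cite{sawon21} and by Beckmann and Song \cite{bs}, says that $(b_2+2k-2)\,\delta\leq 1$. Therefore
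$$b_2\leq\frac{(k+3)(13k+14)}{k+6}-2k+2=11k-23+\frac{192}{k+6}.$$

For $k=3$ we have $b_{\Theta\Theta_2}=2^{12}3^3-b_{\Theta^3}/3$ \cite{sawon21}. By (\ref{HS}) this says $\Td^{1/2}[X]=1/(2-6\delta)$, and Theorem \ref{sign} gives $\delta\geq 3/106$.
\end{prf}

\appendix
\section{The bounds in low degree}

The table lists the Hilbert schemes $S^{[k]}$ and generalized Kummer varieties $T^{[[k]]}$ for $2\leq k\leq 4$, and O'Grady's two examples. The values come from \cite{sawon99,bs,rios}. Each invariant is followed by our upper bound for it.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|c|c|c|c|}
\hline
k & X & b_2 & \Td^{1/2}[X] & \mbox{Theorem \ref{upper}} & 1/\delta & \mbox{Theorem \ref{sign}}\\
\hline\hline
2 & S^{[2]} & 23 & 25/32 & 25/32 & 25 & 25\\
  & T^{[[2]]} & 7 & 27/32 & 27/32 & 9 & 25\\
\hline
3 & S^{[3]} & 23 & 9/16 & 9/16 & 27 & 106/3\\
  & T^{[[3]]} & 7 & 2/3 & 11/16 & 12 & 106/3\\
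  & \mathrm{OG}6 & 8 & 2/3 & 2/3 & 12 & 106/3\\
\hline
4 & S^{[4]} & 23 & 2401/6144 & 1305/3328 & 147/5 & 231/5\\
  & T^{[[4]]} & 7 & 3125/6144 & 143/256 & 15 & 231/5\\
\hline
5 & \mathrm{OG}10 & 24 & 4/15 & 4/15 & 32 & 632/11\\
\hline
\end{array}
$$

\end{document}
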